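\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb R}
\newcommand{\tw}{\widetilde w}
\renewcommand{\div}{\operatorname{div}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Stable implosion for the compressible Navier--Stokes equations\\ of Vaigant and Kazhikhov in $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that an open set of smooth radial data, with density bounded away from zero, leads to finite time implosion for the three-dimensional compressible Navier--Stokes equations with constant shear viscosity and second viscosity $\rho^\beta$, for $\beta$ large. This set is dense in $L^2$ among radial data. In two dimensions the same equations are globally well posed for large data. The singularity is a collapsing bubble, and it follows Rayleigh's law up to a small error in the exponents. The proof uses no self-similar profile and no spectral information.
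\end{abstract}

\tableofcontents

\section{Introduction}

We study the compressible Navier--Stokes system
\begin{equation}\label{NS}
\begin{split}
\p_t\rho+\div(\rho u)&=0,\\
\rho(\p_tu+u\cdot\nabla u)+\nabla\rho^\gamma&=\mu\Delta u+\nabla\big((\mu+\rho^\beta)\div u\big)
\end{split}
\end{equation}
on $\R^3$, where $\mu>0$ is constant and $(\rho,u)\to(\rho_\infty,0)$ at infinity, with $\rho_\infty>0$. A solution \emph{implodes} if its density and its velocity both become unbounded in finite time. Our aim is to show that implosion can occur without any tuning of the radial initial data.

\subsection{Historical background}

For constant viscosities, the first implosions from smooth data were constructed by Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS}. Buckmaster, Cao-Labora and G\'omez-Serrano \cite{BCG} treated $\gamma=7/5$, and Shao, Wang, Wei and Zhang \cite{SWWZ} treated $\gamma=5/3$. Cao-Labora, G\'omez-Serrano, Shi and Staffilani \cite{CGSS} removed the symmetry assumption on the data and included the torus. More recent constructions cover degenerate viscosities \cite{CLZ} and heat conduction \cite{GH}. The earlier theorem of Xin \cite{Xin} is of a different nature, since it needs a compactly supported density.

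These implosions are perturbations of a smooth self-similar Euler flow. The linearized operator may have finitely many unstable modes, which are removed by a topological argument. One therefore obtains a set of data of finite codimension, even in the radial class. The computations of Biasi \cite{Biasi} and the results of Cicortas, Rodnianski and Sandine \cite{CRS} indicate that the instabilities are real.

Stable singularities of related type are known in the absence of viscosity. Chen, Shkoller and Vicol \cite{CSV} found radially stable non-isentropic Euler implosions, and Cialdea \cite{Cialdea} proved the radial stability of Guderley's converging shock. For a defocusing Schr\"odinger equation in dimension twelve, see \cite{OAI}. We know of no such result for a compressible Navier--Stokes system.

The viscosity law in \eqref{NS} is that of Vaigant and Kazhikhov \cite{VK}. They proved that in two dimensions, for $\beta>3$, arbitrarily large smooth data with positive density yield global smooth solutions. Huang and Li \cite{HL} reached $\beta>4/3$ on the torus, and \cite{Li} contains recent work on planar radial flows. In that theory a large exponent $\beta$ is the favourable case, because the viscosity resists compression.

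\subsection{Main result}

We show that in three dimensions a large exponent $\beta$ leads to singularities, and that these are robust. More precisely:
\begin{enumerate}
\item every smooth radial datum satisfying a short list of strict inequalities implodes, at rates that we determine up to a small error in the exponents (\textbf{Theorem \ref{th:main}});
\item these data form an open set, which can be reached from any smooth radial datum by a modification that has arbitrarily small support and $L^2$ norm (\textbf{Theorem \ref{th:open}}).
\end{enumerate}
In particular, the theorem of Vaigant and Kazhikhov has no analogue in $\R^3$, even for generic radial data.

The mechanism differs from that of \cite{MRRS,BCG,CGSS}. A bubble of light fluid is surrounded by dense fluid moving inwards. The second viscosity keeps the dense fluid almost incompressible, and the pressure $\rho^\gamma$ is negligible. The bubble then collapses like Rayleigh's cavity \cite{Ray}, with radius close to $(T-t)^{2/5}$. Its Reynolds number grows during the collapse, so the constant viscosity cannot stop it. For an empty cavity in an incompressible liquid this last observation is due to Zababakhin \cite{Zab}. The compressible inviscid cavity was studied by Hunter \cite{Hunter}.

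There are two difficulties in turning this picture into a proof. The light fluid must stay almost at rest until the wall reaches it, although viscosity transmits signals instantly. Also, the fluid that forms the wall at one scale was inside the bubble at an earlier scale, so it must be compressed to the right density in time.

We use three known tools. The first is the transport equation for $\log\rho+\rho^\beta/\beta$ from \cite{VK}. The second is a maximum principle for the effective pressure, whose one-dimensional version is due to Constantin, Drivas, Nguyen and Pasqualotto \cite{CDNP}. The third is the idea that a rapidly growing viscosity acts as a bound on the density, for which see \cite{LM}. We combine them with a virial identity and an induction on scales. A virial proof of blow-up was asked for, in the case of constant viscosity, in \cite[Problem 1]{SWWZ}.

\subsection{Setup of the problem}

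By rescaling $\rho$, $x$ and $t$ we may assume $\mu=1/2$. Let $\mathcal X$ be the set of radial pairs $(\rho_0,u_0)$ with $\rho_0>0$ and $(\rho_0-\rho_\infty,u_0)\in H^k$ for every $k$. We use the classical local theory \cite{VH,Kaw} in the following form. Each datum in $\mathcal X$ has a unique maximal solution, which is radial and smooth, with $(\rho-\rho_\infty,u)\in C^1([0,T_*);H^k)$ for every $k$. If $T_*<\infty$, then $\|(\rho-\rho_\infty,u)\|_{H^3}+\|1/\rho\|_{L^\infty}$ is unbounded on $[0,T_*)$.

Write $r=|x|$ and $u=-w(r,t)x/r$, so that $w$ is the inward speed. Set
\[
p=\rho^\gamma,\qquad \nu=1+\rho^\beta,\qquad P=p-\nu\div u,\qquad \theta(\rho)=\log\rho+\rho^\beta/\beta .
\]
With $D_t=\p_t+u\cdot\nabla$, and since $\Delta u=\nabla\div u$, the system becomes
\begin{equation}\label{radial}
\rho D_tw=\p_rP,\qquad D_t\theta(\rho)=P-p .
\end{equation}
Define $H$ by $H''=p'/\rho$ and $H(\rho_\infty)=H'(\rho_\infty)=0$. The energy identity reads
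\begin{equation}\label{energy}
E=\int_0^\infty\Big(\tfrac12\rho w^2+H(\rho)\Big)r^2dr,\qquad E'=-\int_0^\infty\nu(\div u)^2r^2dr .
\end{equation}
Let $m(a)=\int_0^a\rho_0r^2dr$ and $\delta=\beta^{-1/2}$. Given a density $\varrho$ and a length $\ell$, put
\[
F_{\varrho,\ell}(a)=(1-\delta)\,\varrho\,\min\Big\{\frac{m(a)}{\varrho\ell^3},\frac{\varrho\ell^3}{m(a)}\Big\}^{\delta}.
\]

\begin{definition}\label{def:data}
An element of $\mathcal X$ is a \emph{bubble datum} if there are numbers
\[
L\ge10\beta^2,\qquad \varrho_0\ge L,\qquad K_0=\varrho_0^\beta,\qquad 0<\ell_0\le K_0^{-2}
\]
for which the following hold.
\begin{itemize}
\item[(D1)] $0.49<\rho_0<0.51$ for $r\le\ell_0$. Moreover $\rho_0>0.49$ and $|\div u_0|<1$ for $r\le2\ell_0$, and $m(2\ell_0)<2\ell_0^3$.
\item[(D2)] $\sup\rho_0<\varrho_0$, and $\rho_0(a)>F_{\varrho_0,\ell_0}(a)$ for $a\ge2\ell_0$.
\item[(D3)] $\int_0^{10\ell_0}\rho_0w_0\,dr>K_0/2$ and $\int_0^\infty\rho_0w_0\,dr<K_0$.
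\item[(D4)] $\inf P(\cdot,0)>-L$ and $E(0)<L$.
\end{itemize}
\end{definition}

\begin{theorem}\label{th:main}
For every $\varepsilon\in(0,1/10)$ there is $\beta_0$ with the following property. Let $\beta\ge\beta_0$, $1\le\gamma\le\beta$ and $\rho_\infty>0$. Then the solution of \eqref{NS} starting from any bubble datum has a finite lifespan $T$. Moreover, there are a constant $C$, depending on the datum, and radii $\mathcal R(t)$ such that for $0\le t<T$
\begin{gather*}
C^{-1}(T-t)^{\frac25+\varepsilon}\le\mathcal R(t)\le C(T-t)^{\frac25-\varepsilon},\qquad \max_{|x|\le\mathcal R(t)}\rho\le0.52,\\
C^{-1}(T-t)^{-\frac15+\varepsilon}\le\max_{|x|\le C\mathcal R(t)}\rho^\beta\le\|\rho(t)\|_{L^\infty}^\beta\le C(T-t)^{-\frac15-\varepsilon},\\
\max_{|x|\le C\mathcal R(t)}|u|\ge C^{-1}(T-t)^{-\frac35+\varepsilon}.
\end{gather*}
\end{theorem}

\begin{theorem}\label{th:open}
Let $\beta,\gamma,\rho_\infty$ be as above. The bubble data form an open subset of $\mathcal X$ for the $H^3$ topology. For every $(\rho_*,u_*)\in\mathcal X$ and $\eta>0$, there is a bubble datum that coincides with $(\rho_*,u_*)$ for $|x|\ge\eta$ and is within $\eta$ of it in $L^2$.
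\end{theorem}

\begin{remark}
The density at the singular point itself stays bounded up to time $T$. In \cite{MRRS,BCG,CGSS} it tends to infinity there.
\end{remark}

\begin{remark}
The result has three limitations. It does not cover constant viscosities, for which stable implosion remains open; Lemma \ref{lem:max} uses $\gamma\le\beta$. Openness is proved only within the radial class. Finally, $\beta_0$ comes from a compactness argument and is not explicit.
\end{remark}

\subsection{Structure of the proof of Theorem \ref{th:main}}

We label particles by their initial radius $a$ and denote their position by $X(a,t)$. A function evaluated at $(a,t)$ is understood to be evaluated along this trajectory. With $dm=\rho_0a^2da=\rho r^2dr$ and $v=1/\rho$, we have $\p_tX=-w$ and $X^3/3=\int_0^av\,dm$. Define
\[
J(a,t)=\int_0^a\frac{w}{X^2}\,dm=\int_0^{X(a,t)}\rho w\,dr,\qquad
B(a,t)=2\int_0^t\!\!\int_0^a\frac{w^2}{X^3}\,dm\,dt',\qquad
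I(a,t)=\int_0^t\big(P(a,t')+L\big)\,dt'.
\]
The quantity $J$ is the time derivative of $\int_0^a X^{-1}dm$ and plays the role of a Reynolds number. The quantity $I$ is the impulse transmitted through the particle $a$. By \eqref{radial}, $\p_t(w/X^2)=\p_mP+2w^2/X^3$. Integrating this and the second equation of \eqref{radial} gives
\begin{align}
J(a,t)-J(a,0)&=I(a,t)-I(0,t)+B(a,t),\qquad 0\le a\le\infty,\label{virial}\\
\theta(\rho(a,t))-\theta(\rho_0(a))&=I(a,t)-\int_0^t\big(p(a,t')+L\big)\,dt'.\label{theta}
\end{align}

Fix a large number $N$ and a smooth nonincreasing cut-off $\chi$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. We measure how much the inside of a bubble of size $\ell$ has been disturbed by
\[
W_\ell(a,t)=I(a,t)+B(a,t)+\int_0^\infty\chi(r/b)^2\rho w^2\,r\,dr,\qquad b=\frac{\ell}{64N}.
\]
Let $q_n=10^{-3}(1-2^{-n-1})$.

\begin{definition}
A triple $(t_n,\ell,K)$ is a \emph{stage of order $n$} if, with $\varrho=K^{1/\beta}$ and $s=\varrho\ell^2/K$, the following hold.
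\begin{itemize}
\item[(S0)] $K\ge4^nK_0$, \ $\ell\le2^{-n}\ell_0$, \ $\ell^3\le m(2\ell)\le2\ell^3$, \ $0\le t_n<T_*$, \ and $t_n+10s\le\ell_0^2$.
\item[(S1)] $W_\ell(a,t_n)\le q_n$ for $a\le\ell$.
\item[(S2)] $\rho(a,t_n)\ge F_{\varrho,\ell}(a)$ for $a\ge2\ell$.
\item[(S3)] $J(\infty,t_n)\le K$, and $J(a,t_n)\ge K/2$ for some $a$ with $m(a)\le10^5\varrho\ell^3$.
\end{itemize}
\end{definition}

For a bubble datum, $(0,\ell_0,K_0)$ is a stage of order $0$. Here (S1) holds because (D1) gives $|w_0|\le r$ for $r\le2\ell_0$. The main step is the following.

\begin{proposition}\label{prop:step}
For every sufficiently large $N$ there is $\beta_0(N)$ such that the following holds for $\beta\ge\beta_0(N)$, $1\le\gamma\le\beta$ and any bubble datum. If $(t_n,\ell,K)$ is a stage of order $n$, there is a stage $(t_{n+1},\ell',K')$ of order $n+1$ with
\begin{equation}\label{ratios}
\frac s{10}\le t_{n+1}-t_n\le5s,\qquad \frac1{8N}\le\frac{\ell'}{\ell}\le\frac3N,\qquad \frac{\sqrt N}4\le\frac{K'}K\le2\sqrt N .
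\end{equation}
Moreover, for $t_n\le t\le t_{n+1}$,
\begin{equation}\label{sizes}
\max_{r\le\ell/(10N)}\rho\le0.52,\qquad \frac\varrho2\le\max_{r\le100\ell}\rho\le\|\rho\|_{L^\infty}\le2\varrho,\qquad \max_{r\le100\ell}w\ge\frac{\ell}{600s}.
\end{equation}
\end{proposition}

To prove it, we first bound the density from above using \eqref{virial} and \eqref{theta}. The maximum principle propagates the lower bound (S2). The two bounds agree as $\beta\to\infty$, so the dense fluid becomes incompressible in the limit, and \eqref{virial} turns into Rayleigh's equation. In particular the wall accelerates. A layer of fluid can only be accelerated by an impulse, and by \eqref{theta} an impulse compresses it. This restores (S2) at the next scale.

\subsection{Organization of the paper}

Section \ref{sec:apriori} contains the maximum principle and its consequences. Section \ref{sec:collapse} proves Proposition \ref{prop:step} and Theorem \ref{th:main}. The Appendix contains a continuation criterion and the proof of Theorem \ref{th:open}.

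\subsection{Notation}

In Sections \ref{sec:apriori} and \ref{sec:collapse}, $C,c>0$ are absolute constants, and $C_N,c_N>0$ depend only on $N$. The symbol $o(1)$ denotes a quantity that tends to zero as $\beta\to\infty$ with $N$ fixed. We write $w_-=\max\{-w,0\}$.

\section{A priori estimates}\label{sec:apriori}

From now on we consider a bubble datum, with $\beta$ large and $1\le\gamma\le\beta$. In particular $p\le\nu$.

\begin{lemma}[Maximum principle]\label{lem:max}
On $[0,T_*)$ we have $P>-L$ and $\div u\le2L$. Consequently $I$ is nonnegative and nondecreasing in $t$, and for $t_1\le t_2$
\begin{equation}\label{mono}
\rho(a,t_2)\ge e^{-2L(t_2-t_1)}\rho(a,t_1),\qquad X(a,t_2)\le e^{L(t_2-t_1)}X(a,t_1).
\end{equation}
Moreover,
\begin{gather}
\tw:=w+Lr\ge0,\qquad r^2\tw\ \text{ is nondecreasing in }r,\label{flux}\\
\int_0^\infty\rho w_-\,dr\le2L\max\{1,\|\rho\|_{L^\infty}\}.\label{neg}
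\end{gather}
\end{lemma}

\begin{proof}
Let $D=\div u$. As $\nabla u$ is symmetric, $D_tD=-\div(\rho^{-1}\nabla P)-|\nabla u|^2$. Hence
\begin{equation}\label{Peq}
D_tP=\nu\div(\rho^{-1}\nabla P)+\nu|\nabla u|^2+\beta\rho^\beta D^2-\gamma pD .
\end{equation}
At infinity $P\to\rho_\infty^\gamma>0$. If the first claim fails, there is thus a first time and a point at which $P=-L$. At that point $D_tP\le0$, $\div(\rho^{-1}\nabla P)\ge0$ and $D=(p+L)/\nu>0$. Since $|\nabla u|^2\ge D^2/3$, we obtain
\[
\Big(\frac13+\frac{\beta\rho^\beta}{1+\rho^\beta}\Big)(p+L)\le\gamma p .
\]
If $\rho^\beta\ge3\beta$, the first factor is at least $\beta\ge\gamma$. If $\rho^\beta<3\beta$, then $\gamma p\le3\beta^2<L/3$. Both cases are impossible.

Thus $P>-L$, and $D\le(p+L)/\nu\le2L$. The identity $\p_r(r^2\tw)=r^2(3L-D)$ gives \eqref{flux}, and \eqref{mono} follows. For \eqref{neg}, use $w_-\le Lr$ when $r\le1$, and use $\int_1^\infty\rho|w|\,dr\le(2E\|\rho\|_{L^\infty})^{1/2}$ with $E<L$.
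\end{proof}

We also need the total inward momentum $G(a,t)=\int_0^aw\,dm$.

\begin{lemma}\label{lem:imp}
The following hold at all times up to $\ell_0^2$ at which the solution exists.
\begin{enumerate}
\item[(i)] If $\rho(a,t_1)\ge0.4$ and $t_1\le t_2$, then $I(a,t_2)-I(a,t_1)\le1+\rho(a,t_2)^\beta$.
\item[(ii)] $\p_tG\le X^2\p_tI$. For $a\le2\ell_0$ we have $\int_0^a\tw\,dm\le Ca^2\big(I(a,t)+La^2\big)$.
\item[(iii)] If $\alpha\le\ell_0$ and $I(\cdot,t)\le10^{-3}$ on $[0,\alpha]$, then $0.48\le\rho(a,t)\le0.52$ and $0.99a\le X(a,t)\le1.01a$ for $a\le\alpha$.
\end{enumerate}
\end{lemma}

\begin{proof}
Note that $\beta L\ell_0^2=o(1)$. By \eqref{mono}, $\int_{t_1}^{t_2}(p+L)\,dt\le o(1)(1+\rho(a,t_2)^\beta)$. Since $\theta(\rho)\le2\rho^\beta/\beta$ and $\theta(0.4)>-0.92$, (i) follows from \eqref{theta}.

Next,
\[
\p_tG=\int_0^Xr^2\p_rP\,dr=X^2P(a,t)-2\int_0^XPr\,dr\le X^2\big(P(a,t)+L\big).
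\]
For $a\le2\ell_0$ we have $X\le1.01a$, $|w_0(a)|\le a$ and $m(a)\le2a^3$. This gives (ii).

In (iii), \eqref{theta} and \eqref{mono} give $1-o(1)\le\rho/\rho_0\le e^{0.001}$. We conclude using (D1) and $X^3/3=\int_0^av\,dm$.
\end{proof}

\section{Propagation of the collapse}\label{sec:collapse}

Fix $N$ larger than an absolute constant. If Proposition \ref{prop:step} fails for this $N$, there is a sequence of counterexamples with $\beta\to\infty$. The exponent $\gamma$, the datum, the order $n$ and the stage may all vary along it, and we omit its index. We will show that the conclusion holds for all late terms of a subsequence, which is a contradiction.

By (S0) and the conditions on $L,\varrho_0,\ell_0$, we have $\varrho\ge L\to\infty$, $L\varrho/K=o(1)$ and
\begin{equation}\label{small}
Ls\le\epsilon:=\frac s{\ell^2}+L\ell^2\le K^{-1/2}+L\ell^2\le o(1)\,2^{-n}.
\end{equation}

\subsection{Bootstrap of bounds}

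Let $t^*$ be the supremum of the times $t<T_*$ such that, on $[t_n,t]$,
\begin{align}
&W_\ell(a,\cdot)\le q_{n+1}\quad\text{for }a\le\ell/(8N),\tag{B1}\\
&J(\infty,\cdot)\le2\sqrt N\,K,\tag{B2}\\
&t-t_n\le5s,\tag{B3}\\
&X(2\ell,\cdot)\ge\ell/N.\tag{B4}
\end{align}
All four inequalities are strict at $t_n$, so $t_n<t^*<\ell_0^2$. The estimates below refer to this interval.

\begin{lemma}\label{lem:upper}
$\|\rho\|_{L^\infty}\le(1+o(1))\varrho$.
\end{lemma}

\begin{proof}
Let $M=\|\rho(t)\|_{L^\infty}$; we may assume $M\ge\varrho$. By \eqref{virial}, \eqref{neg} and (B1),
\[
I(a,t)\le I(0,t)+J(a,t)-J(a,0)\le1+J(\infty,t)+4LM .
\]
Also $\theta(\rho_0)\le K_0\le K$. So \eqref{theta} gives $M^\beta/\beta\le3\sqrt NK+4LM$. As $M\ge L\ge10\beta^2$, the last term is at most $M^\beta/(2\beta)$. Therefore $M\le(6\beta\sqrt N)^{1/\beta}\varrho$.
\end{proof}

\subsection{Estimates inside the bubble}

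\begin{lemma}\label{lem:core}
We have $t^*<T_*$. With $e(t)=\frac12\int_0^\infty\chi(r/b)^2\rho w^2r\,dr$,
\begin{equation}\label{core}
2e'+2\int_0^b\frac{\rho w^2}r\,dr\le\frac C{b^2}.
\end{equation}
\end{lemma}

\begin{proof}
By (B1) and Lemma \ref{lem:imp}(iii), the ball $r\le4b$ consists of particles with $a\le\ell/(8N)$. In this ball $0.48\le\rho\le0.52$, so $\nu=1+o(1)$ and $p\le1$. By \eqref{virial} and (B1), $\int_0^{4b}\rho\tw\,dr\le10^{-3}+o(1)$. By \eqref{flux}, $\int_r^{2r}\rho\tw\,dr'\ge0.24\,r\tw(r)$ for $r\le2b$. Hence
\[
|w|\le\frac1{100\,r}\qquad\text{for }r\le2b.
\]
Let $g=\chi(r/b)w$, $h=w\,\p_r[\chi(r/b)]$ and $\mathcal D=\int(g_r^2+2g^2/r^2)\,r\,dr$. Testing the first equation of \eqref{radial} against $\chi(r/b)^2wr$ gives
\[
e'=-\int\nu\Big(g_r+\frac{2g}r-h\Big)\Big(g_r+\frac gr+h\Big)r\,dr-\int p\,\chi(r/b)\Big(g_r+\frac gr+h\Big)r\,dr+\int\rho w\Big(\frac{g^2}2-ghr\Big)dr .
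\]
Since $\int gg_r\,dr=0$, we have $\int(g_r+2g/r)(g_r+g/r)\,r\,dr=\mathcal D$. The function $h$ is supported in $[b,2b]$, with $|h|\le Cb^{-2}$. Moreover $\int\rho|w|g^2dr\le\mathcal D/100$. Young's inequality now gives $e'+\mathcal D/2\le Cb^{-2}$, which implies \eqref{core}.

It follows that $\sup_{r\le b}w^2\le C\mathcal D$ is integrable on $[t_n,t^*)$. So is $\sup_{r\ge b}w^2\le Cb^{-1}\|\div u\|_{L^2}^2$, by \eqref{energy}. Lemmas \ref{lem:upper} and \ref{lem:cont} then give $t^*<T_*$.
\end{proof}

The next lemma says that the wall is sharp. Either the inner fluid is undisturbed, or the fluid just outside it has already been compressed to a negligible volume.

\begin{lemma}\label{lem:dich}
Let $t\in[t_n,t^*]$ and $\ell/(4N)\le\alpha\le\ell$. At least one of the following holds.
\begin{enumerate}
\item[(a)] $W_\ell(a,t)<q_{n+1}$ for all $a\le\alpha/2$.
\item[(b)] $\rho(a,t)^\beta\ge c_NK/\varrho$ for all $a\in[\alpha,2\ell]$, and $X(2\ell,t)^3-X(\alpha,t)^3=o(1)\ell^3$.
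\end{enumerate}
\end{lemma}

\begin{proof}
Let $\kappa>0$ be a small absolute constant. Suppose first that $I(a,t)>\kappa a^2/s$ for all $a\in[\alpha,2\ell]$. Since $\ell^2/s=K/\varrho\to\infty$, Lemma \ref{lem:imp}(i) gives the density bound in (b). In particular $\rho\to\infty$ on these particles, whose mass is at most $2\ell^3$. This proves (b).

Otherwise $I(a_0,t)\le\kappa a_0^2/s$ for some $a_0\in[\alpha,2\ell]$. Put $\bar a=\min\{a_0,\ell\}\ge\alpha$. We prove (a) in three steps.

\smallskip\emph{Step 1. Small momentum gives small compression.} Suppose that $z\le\ell$ and that $\int_0^z\tw\,dm\le\Gamma z^4/s$ throughout $[t_n,t]$. We claim that
\begin{equation}\label{claim}
v(a,t_n)-v(a,t)\le C(\Gamma+Ls)\qquad\text{for some }a\in[3z/4,7z/8].
\end{equation}
For $a\le z$ let
\[
V(a)=\int_0^a\big(v(\cdot,t_n)-v(\cdot,t)\big)dm=\int_{t_n}^tX^2w\,dt'\le2z^2\int_{t_n}^t\tw\,dt'.
\]
Averaging over $[7z/8,z]$, we find a label in that interval with $V\le C\Gamma z^3$. By \eqref{mono}, $v(\cdot,t_n)-v(\cdot,t)\ge-CLs$ on $[0,z]$. Averaging over $[3z/4,7z/8]$ now proves \eqref{claim}.

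\smallskip\emph{Step 2. A particle that transmits almost no impulse.} By Lemma \ref{lem:imp}(ii) and the monotonicity of $I$, Step 1 applies with $z=\bar a$ and $\Gamma=C\kappa+o(1)$. Call $a_1$ the label that it produces. Since $\rho(a_1,t_n)\le0.52$, we get $\rho(a_1,t)\le0.6$ if $\kappa$ is small. Lemma \ref{lem:imp}(i) gives $I(a_1,t)\le2$, and so
\begin{equation}\label{mom}
\int_0^{a_1}\tw\,dm\le Ca_1^2\qquad\text{throughout }[t_n,t].
\end{equation}
Apply Step 1 again, with $z=a_1$ and $\Gamma=Cs/a_1^2$. We obtain $a_2\in[\alpha/2,7a_1/8]$ with $v(a_2,t_n)-v(a_2,t)\le C_N\epsilon$. By \eqref{mono}, $\rho(a_2,\cdot)\le1$ on $[t_n,t]$. Hence \eqref{theta} yields
\[
I(a_2,t)-I(a_2,t_n)\le C_N\epsilon .
\]

\smallskip\emph{Step 3. Conclusion.} Apply \eqref{flux} on the particles $[a_2,a_1]$ and use \eqref{mom}. This gives $r^2\tw\le C\ell$ for $r\le X(a_2,\cdot)$, so $|w|\le C_N/\ell$ for $b\le r\le X(a_2,\cdot)$. This annulus therefore contributes at most $C_Ns/\ell^2$ to $B(a_2,t)-B(a_2,t_n)$. Together with \eqref{core} and (S1), we get $W_\ell(a_2,t)\le q_n+C_N\epsilon$. Finally, for $a\le a_2$, \eqref{virial} and \eqref{flux} give
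\[
W_\ell(a,t)-W_\ell(a_2,t)=\int_a^{a_2}\rho_0w_0\,dr-\int_a^{a_2}\frac w{X^2}\,dm\le C_NL\ell^2 .
\]
By \eqref{small}, $q_n+C_N\epsilon<q_{n+1}$ for large $\beta$. This proves (a).
\end{proof}

Take $\alpha=\ell/(4N)$. Alternative (b) would give $X(2\ell,t)\le\ell/(3N)$, contrary to (B4). Hence (B1) is strict on $[t_n,t^*]$.

\subsection{The incompressible limit}

In this subsection and the next we use the time $\tau=(t-t_n)/s\in[0,\tau^*]$ and the following units, keeping the same letters:
\[
r,X:\ \ell,\qquad \rho:\ \varrho,\qquad m:\ \varrho\ell^3,\qquad w,\tw:\ \ell/s,\qquad J,I,B:\ K,\qquad G:\ K\ell^2 .
\]
The formulas defining $J$, $B$ and $G$ are unchanged. We label particles by their mass $m$, and from now on $I$ and $B$ denote increments since $\tau=0$.

The \emph{wall} is the particle $a=2\ell$. Its mass is $m_w\in[1/\varrho,2/\varrho]$, which tends to zero. Let $R_\beta(\tau)\ge1/N$ be its position. By (S1), $0.99\le R_\beta(0)\le2+o(1)$.

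By (S2), \eqref{mono} and Lemma \ref{lem:upper},
\begin{equation}\label{dens}
(1-o(1))\min\{m,1/m\}^\delta\le\rho\le1+o(1)\qquad\text{for }m\ge m_w .
\end{equation}
Since $\delta\to0$, it follows that for each fixed $\Lambda$
\begin{equation}\label{incomp}
X(m,\tau)^3=R_\beta(\tau)^3+3m+o(1)\qquad\text{uniformly for }m_w\le m\le\Lambda,\ \tau\le\tau^*.
\end{equation}
In particular, a particle at radius $r\ge3$ has $1\le m\le r^3$, and so $\rho\ge r^{-3\delta}/2$ there. By \eqref{neg}, $\int_0^{2/\ell}\rho\tw\,dr\le J(\infty,\tau)+o(1)$. Using \eqref{flux} on $[\bar r,2\bar r]$ with $\bar r=\max\{r,3\}$, we obtain
\begin{equation}\label{speed}
r^2\tw\le C\big(1+J(\infty,\tau)\big)(1+r)^{3/2}\qquad\text{for }r\le1/\ell .
\end{equation}
Note also that $\tw-w=Lsr$ in these units.

Thus the functions $R_\beta$ are uniformly Lipschitz. Extend them by constants for $\tau>\tau^*$. Along a subsequence, $\tau^*\to\bar\tau\in[0,5]$ and $R_\beta\to R$ uniformly, with $R\ge1/N$ and $R_0:=R(0)\in[0.99,2]$. On $[0,\bar\tau]$ set
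\[
j=-RR',\qquad \bar X=(R^3+3m)^{1/3},\qquad Q(\tau)=\int_0^\tau\frac{j^2}{2R^2}\,d\tau'.
\]
We call $\tau\in(0,\bar\tau)$ \emph{regular} if $R'(\tau)$ exists.

\begin{lemma}[Rayleigh's law]\label{lem:ray}
We have $J(\infty,\tau)\le1+Q(\min\{\tau,\bar\tau\})+o(1)$, uniformly on $[0,\tau^*]$. At every regular time,
\begin{gather}
J(m,\tau)\longrightarrow j\,(1-R/\bar X)\qquad\text{for all }m>0,\label{Jlim}\\
\tfrac12(R_0/R)^{1/2}\le\tfrac12+Q\le j\le1+Q\le(R_0/R)^{1/2}.\label{ray}
\end{gather}
\end{lemma}

\begin{proof}
We first show that nothing concentrates inside the bubble or at infinity. By (B1) and \eqref{virial}, the particles with $a\le\ell/(8N)$ contribute $o(1)$ to $J$ and to $B$, and $I(0,\tau)=o(1)$. All other particles have $X\ge c_N$. Therefore \eqref{speed} gives
\begin{equation}\label{inner}
J(m_w,\tau)=o(1),\qquad B(\lambda,\tau)\le C_N\lambda+o(1)\quad\text{for }0<\lambda\le1 .
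\end{equation}
For $\Lambda\ge3$, the region $\Lambda\le r\le1/\ell$ contributes at most $C_N/\Lambda+o(1)$ to $B(\infty,\tau)$, again by \eqref{speed}. The region $r\ge1/\ell$ contributes at most $20Ls/K=o(1)$, because $E<L$. The same bounds show that $B(\infty,\cdot)$ increases by at most $C_N|\tau-\tau'|+o(1)$ between any two times $\tau,\tau'$.

By \eqref{virial}, $J(m,\cdot)$ is the sum of a nondecreasing function and a uniform $o(1)$. By \eqref{incomp},
\[
\int_{m_w}^m\frac{dm'}X\longrightarrow\frac{\bar X^2-R^2}2
\]
uniformly in time. The derivative of the left side is $J(m,\tau)-J(m_w,\tau)$. Comparing it with forward and backward difference quotients, as one does for convex functions, we see that it converges to the derivative of the right side at every regular time. This is \eqref{Jlim}.

At such a time, the function $A=X^2\tw$ is nondecreasing in $m$ and locally bounded. By \eqref{Jlim},
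\[
\int_{m_1}^{m_2}AX^{-4}dm\longrightarrow jR\int_{m_1}^{m_2}\bar X^{-4}dm\qquad\text{for all }0<m_1<m_2 .
\]
Hence $A\to jR$ for every $m>0$. Dominated convergence and \eqref{inner} give
\[
B(m,\tau)\longrightarrow\int_0^\tau\frac{j^2}{2R^2}\Big(1-\frac{R^4}{\bar X^4}\Big)d\tau' .
\]
By the first paragraph, $B(\infty,\cdot)\to Q$ uniformly. Now $J(\infty,0)\le1$, and $I(\infty,\tau)=o(1)$ because $\rho_\infty^\gamma\le K_0$. So \eqref{virial} proves the first assertion of the lemma. Letting $m\to\infty$ in \eqref{Jlim} and using \eqref{neg}, we deduce $j\le1+Q$.

For $m\ge10^5$, (S3) and \eqref{neg} give $J(m,0)\ge\frac12-o(1)$. Thus $J(m,\tau)\ge\frac12+B(m,\tau)-o(1)$, and letting $m\to\infty$ gives $j\ge\frac12+Q$. Finally, $Q'=\frac j2(\log\frac1R)'$ almost everywhere. Inserting the two bounds on $j$ and integrating yields the outer inequalities in \eqref{ray}.
\end{proof}

By the lemma, $J(\infty,\tau)\le\sqrt{2N}+o(1)$, so (B2) is strict. Since $-(R^2)'=2j\ge1$, we have $\bar\tau\le4$, so (B3) is strict as well. Both statements also hold if $\bar\tau=0$. As $t^*<T_*$, equality must hold in (B4) at time $t^*$. Therefore
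\[
R(\bar\tau)=1/N,\qquad \bar\tau>0 .
\]

\subsection{The next stage}

Fix a regular time $\tau_1$ with $R_1:=R(\tau_1)\in(1/N,2/N)$. Set
\[
t_{n+1}=t_n+s\tau_1,\qquad K'=K\,J(\infty,\tau_1),\qquad \varrho'=(K')^{1/\beta}.
\]
Let $\ell'$ be the largest number in $[0,\ell]$ such that $W_\ell(a,t_{n+1})\le q_{n+1}$ for all $a\le\ell'$.

\smallskip\emph{Proof of \eqref{ratios}, (S0) and (S1).} By \eqref{ray}, $-R'\le\sqrt2R^{-3/2}$, which gives $\tau_1\ge1/10$. Also $j(\tau_1)\ge0.35\sqrt N$. Together with \eqref{Jlim} and (B2), this gives the bounds on $K'/K$. By (B1), $\ell'\ge\ell/(8N)$. By Lemma \ref{lem:imp}(iii), $0.99\,\ell'/\ell\le R_\beta(\tau_1)\le2/N$. This proves \eqref{ratios}.

For large $N$, (S0) follows from \eqref{ratios} and (D1). Since $W_{\ell'}\le W_\ell$, (S1) holds too. We record that the new unit of mass is
\[
\zeta=\frac{\varrho'\ell'^3}{\varrho\ell^3}\in\Big[\frac1{512N^3},\frac{28}{N^3}\Big].
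\]

\smallskip\emph{Proof of (S3).} Take $m=9R_1^3\le10^5\zeta$, so that $\bar X(m,\tau_1)>3R_1$. By Lemma \ref{lem:ray},
\[
J(m,\tau_1)\ge\tfrac23j(\tau_1)-o(1),\qquad J(\infty,\tau_1)\le j(\tau_1)+\tfrac12+o(1).
\]
As $j(\tau_1)$ is large, the first quantity exceeds half of the second.

\smallskip
It remains to prove (S2). This is where the acceleration of the wall is used. Let $m_*=20N^{-3/2}$, and note that $m_*\ge2\sqrt\zeta$.

\begin{lemma}\label{lem:acc}
For $m_w\le m\le m_*$ we have $I(m,\tau_1)\ge m$.
\end{lemma}

\begin{proof}
Let $m_c$ be the mass of the particle $a=\ell$. By (D1), $m_c\le m_w/5$.

At $\tau=0$, Lemma \ref{lem:imp}(ii) and (S1) give $G(m_c,0)\le C/K\le Cm_w$. The particles between $m_c$ and $m_*$ have $0.99\le X\le3$ at that time. Since $J(\infty,0)\le1$, \eqref{speed} bounds their speed by an absolute constant. Thus
\begin{equation}\label{G0}
G(m,0)\le Cm\qquad\text{for }m_w\le m\le m_*,
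\end{equation}
with $C$ independent of $N$.

Now consider the subinterval of $(0,\tau_1)$ on which $N^{-1/2}\le R\le2N^{-1/2}$. There, alternative (a) of Lemma \ref{lem:dich} with $\alpha=\ell$ is impossible, since it would force $R_\beta\ge0.49$. So (b) holds, and $X(m_c,\cdot)\to R$ on this interval. By \eqref{ray}, $-R'\ge cN^{3/4}$ on it. The mean value theorem provides a time $\tau_2$ in the interval, depending on $\beta$, with $w(m_c,\tau_2)\ge cN^{3/4}$.

At time $\tau_2$, \eqref{incomp} shows that all particles between $m_c$ and $m_*$ have radius comparable to $N^{-1/2}$. By \eqref{flux}, they all have $w\ge cN^{3/4}$. The particles below $m_c$ have $w\ge-o(1)$. Hence
\[
G(m,\tau_2)\ge cN^{3/4}m\qquad\text{for }m_w\le m\le m_* .
\]
By Lemma \ref{lem:imp}(ii), $G(m,\tau_2)-G(m,0)\le9I(m,\tau_1)$. Comparing with \eqref{G0} proves the lemma for $N$ large.
\end{proof}

\smallskip\emph{Proof of (S2).} In the present units, we must show that all particles with $a\ge2\ell'$ satisfy
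\begin{equation}\label{goal}
\rho(m,\tau_1)\ge(1-\delta)\frac{\varrho'}\varrho\min\{m/\zeta,\zeta/m\}^\delta,\qquad\text{where }\ \frac{\varrho'}\varrho\le(2\sqrt N)^{1/\beta}.
\end{equation}
Suppose first that $m\ge m_*$. Then $\min\{m,1/m\}\ge2\min\{m/\zeta,\zeta/m\}$. By the old (S2) and \eqref{mono}, it suffices to have $2^\delta e^{-10Ls}\ge(2\sqrt N)^{1/\beta}$. This holds for large $\beta$, because $\delta=\beta^{-1/2}$ and $Ls\le1/\beta$.

For the remaining particles we claim that
\begin{equation}\label{new}
\rho(m,\tau_1)^\beta\ge c_Nm .
\end{equation}
If $m_w\le m\le m_*$, Lemmas \ref{lem:acc} and \ref{lem:imp}(i) give $\rho^\beta\ge m-1/K\ge m/2$. If $2\ell'\le a\le2\ell$, apply Lemma \ref{lem:dich} at $t_{n+1}$ with $\alpha=2\ell'$. Alternative (a) contradicts the maximality of $\ell'$. So (b) holds, and $\rho^\beta\ge c_N/\varrho\ge c_Nm/2$. This proves \eqref{new}.

By \eqref{new}, $\rho\ge(c_N\zeta)^{1/\beta}\min\{m/\zeta,1\}^{1/\beta}$. This implies \eqref{goal}, since $1/\beta=o(\delta)$.

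\smallskip\emph{Proof of \eqref{sizes}.} The density bounds follow from (B1), \eqref{dens} and \eqref{incomp}, together with Lemmas \ref{lem:imp}(iii) and \ref{lem:upper}. For the speed, $J(10^5,\tau)\ge1/3$ while $X(10^5,\tau)\le100$ and $\rho\le2$. Hence $w\ge1/600$ somewhere in $r\le100$.

All the conclusions of Proposition \ref{prop:step} therefore hold for late terms of the subsequence. This contradiction proves the proposition.\qed

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{th:main}]
Iterate Proposition \ref{prop:step}, starting from $(0,\ell_0,K_0)$. We obtain stages $(t_n,\ell_n,K_n)$ of all orders. Let $s_n=K_n^{1/\beta-1}\ell_n^2$. By \eqref{ratios}, for $\beta$ large,
\[
cN^{-5/2}\le s_{n+1}/s_n\le CN^{-5/2}.
\]
So $t_n$ increases to a finite limit $T\le T_*$. By \eqref{sizes} the density is unbounded as $t\to T$, and therefore $T=T_*$.

For $t_n\le t<t_{n+1}$ put $\mathcal R(t)=\ell_n/(10N)$. On this interval $s_{n+1}/10\le T-t\le10s_n$. The numbers
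\[
\log(\ell_0/\ell_n),\qquad \log(K_n/K_0),\qquad \log(s_0/s_n)
\]
equal $n\log N$, $\frac12n\log N$ and $\frac52n\log N$ respectively, up to errors bounded by $Cn$ with $C$ absolute. Hence \eqref{sizes} gives the stated estimates, with errors $O(1/\log N)$ in the exponents. It remains to choose $N$ in terms of $\varepsilon$, and then $\beta_0=\beta_0(N)$.
\end{proof}

\section{Appendix}

\begin{lemma}[Continuation]\label{lem:cont}
Consider a bubble datum and a finite time $\bar t\le T_*$. If $\rho$ is bounded on $[0,\bar t)$ and $\int_0^{\bar t}\|u\|_{L^\infty}^2dt<\infty$, then $\bar t<T_*$.
\end{lemma}

\begin{proof}
Here implicit constants may depend on the solution and on all parameters. By \eqref{mono}, $\rho$ is bounded below. Let $p_\infty=\rho_\infty^\gamma$, $f=P-p_\infty$ and $D=\div u=(p-p_\infty-f)/\nu$. By \eqref{energy}, $p-p_\infty$ is bounded in $L^2\cap L^\infty$. Since $u$ is radial, $\|\nabla u\|_{L^q}\lesssim\|D\|_{L^q}\lesssim1+\|f\|_{L^q}$ for $2\le q\le\infty$. Testing \eqref{Peq} against $q|f|^{q-2}f/\nu$, with $q\ge4$, gives
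\begin{equation}\label{moser}
\frac d{dt}\int\frac{|f|^q}\nu\,dx+c\int\big|\nabla|f|^{q/2}\big|^2dx\lesssim q\int\Big((|\nabla u|^2+|D|)|f|^{q-1}+|D||f|^q\Big)dx .
\end{equation}
For $q=4$ the right side is $\lesssim1+\|f\|_{L^4}^4+\|f\|_{L^5}^5$. Writing $f/\nu=(p-p_\infty)/\nu-\div u$ and integrating by parts,
\[
\|f\|_{L^5}^5\lesssim\|f\|_{L^4}^4+\|u\|_{L^\infty}\|f\|_{L^4}^2\|f\nabla f\|_{L^2}.
\]
Gr\"onwall's inequality now bounds $f$, and hence $\nabla u$, in $L^4$. The coefficients on the right of \eqref{moser} are then bounded in $L^2+L^4$. As $2>3/2$, Moser's iteration bounds $f$ in $L^\infty$. So $u$ is bounded in $W^{1,\infty}$.

It follows that $X/a$ and $\p_aX$ are bounded above and below. Differentiating \eqref{virial} in $a$ shows that $\p_aI$ is bounded. Differentiating \eqref{theta} and using Gr\"onwall's inequality, we bound $\rho$ in $W^{1,\infty}$. Finally, write
\[
\rho^{-1}\nabla(\nu D)=\nabla(\nu D/\rho)+\nu D\rho^{-2}\nabla\rho .
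\]
For $Y=\|(\rho-\rho_\infty,u)\|_{H^3}^2$, the usual product and commutator estimates give
\[
Y'+c\|\nabla u\|_{H^3}^2\lesssim Y+Y^{1/2}\|\nabla u\|_{H^3}.
\]
Thus $Y$ is bounded on $[0,\bar t)$, and $\bar t<T_*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:open}]
For fixed $L,\varrho_0,\ell_0$, the conditions (D1)--(D4) are strict inequalities between quantities that are continuous in $H^3$. In (D2) and (D4) there is a uniform margin at infinity, since $F_{\varrho_0,\ell_0}\to0$ and $P\to\rho_\infty^\gamma$ there. This proves openness.

Now let $(\rho_*,u_*)\in\mathcal X$, with inward speed $w_*$. For $0<\sigma<1$, put $u^\sigma=(1-\chi(r/2\sigma))u_*$. Since $u_*(0)=0$, $\div u^\sigma$ is bounded uniformly in $\sigma$. Choose $L\ge10\beta^2$ with
\[
L>E(\rho_*,u_*)+1,\qquad L>(1+\|\rho_*\|_{L^\infty}^\beta)\big(1+\sup_\sigma\|\div u^\sigma\|_{L^\infty}\big).
\]
Then choose $\varrho_0\ge L$ with $\varrho_0>2\|\rho_*\|_{L^\infty}$ and $K_0=\varrho_0^\beta>100\int_0^\infty\rho_*|w_*|\,dr$. Let $\bar\varrho=(1-\delta/2)\varrho_0$. We take $\sigma$ small, and then $\ell_0$ much smaller.

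Let $\rho_0$ be a smooth function that equals $1/2$ for $r\le(2-1/(10\varrho_0))\ell_0$, increases to $\bar\varrho$ at $r=2\ell_0$, and is given by
\[
\rho_0=\chi(r/\sigma)\bar\varrho+(1-\chi(r/\sigma))\rho_*\qquad\text{for }r\ge2\ell_0 .
\]
Let $A$ be smooth and nondecreasing, zero for $r\le2\ell_0$, equal to a constant $A_\infty$ for $r\ge3\ell_0$, and normalized by $\bar\varrho\int_0^\infty Ar^{-2}dr=0.9K_0$. Then $\bar\varrho A_\infty\le2.7K_0\ell_0$. Define
\[
u_0=u^\sigma-A(r)\chi(r/2\sigma)\frac x{r^3}.
\]

Condition (D1) is immediate. Condition (D2) holds because $F_{\varrho_0,\ell_0}<\bar\varrho$, and because $F_{\varrho_0,\ell_0}\to0$ uniformly on $[\sigma,\infty)$ as $\ell_0\to0$. The first integral in (D3) is at least $0.63K_0$, and the second is at most $0.91K_0$.

For (D4), we have $\div u_0\le0$ when $r\le2\sigma$. When $r\ge2\sigma$, we have $\rho_0=\rho_*$ and $|\div(u_0-u^\sigma)|\le CA_\infty\sigma^{-3}\le1$. Hence $\inf P(\cdot,0)>-L$.

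The datum equals $(\rho_*,u_*)$ for $r\ge4\sigma$, and $\|A/r^2\|_{L^2(\R^3)}^2\le CK_0^2\ell_0$. Therefore, as $\sigma,\ell_0\to0$, the datum converges to $(\rho_*,u_*)$ in $L^2$, and its energy converges to $E(\rho_*,u_*)<L$. This completes the proof.
\end{proof}

\end{document}
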